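\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\supp{\operatorname{supp}}
\newcommand\vol{\operatorname{vol}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Id{\operatorname{Id}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cR{\mathcal{R}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cE{\mathcal{E}}
\newcommand\sX{\mathsf{X}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
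\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Complex scaling on asymptotically hyperbolic spaces]{Complex scaling on asymptotically hyperbolic spaces and resonances in sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an even asymptotically hyperbolic metric which is real analytic near infinity, we identify the resonances with the eigenvalues of one elliptic differential operator on a closed manifold. This manifold is the double of the space, with its two halves joined through the complex domain. For globally analytic metrics we use the same geometry to carry the high energy theory from strips to sectors. Without trapping there is a resonance-free sector, in which the resolvent satisfies a non-trapping estimate. With hyperbolic trapping a fractal Weyl upper bound holds uniformly at all depths up to the size of the frequency. With arbitrary trapping the number of resonances is bounded in terms of the volume of slowly escaping geodesics.
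\end{abstract}

\maketitle

\section{Introduction}
This paper concerns resonances of asymptotically hyperbolic spaces whose distance to the real axis may be comparable to their frequency. The method of Vasy \cite{Vasy:AH, Vasy:Kerr} continues a conjugate of the Laplacian across the conformal boundary. It produces a non-elliptic Fredholm problem and high energy estimates in strips. The Sobolev order it requires grows with the width of the strip, so it does not reach sectors. For analytic metrics we go around the boundary, through the complex domain. This gives an elliptic eigenvalue problem, valid in the whole plane, and it leads to high energy results in sectors.

Let $X_0$ be a compact connected manifold of dimension $n\geq2$, with interior $X$ and boundary $Y\neq\emptyset$. A metric $g$ on $X$ is {\em even asymptotically hyperbolic} if on a collar $[0,a_0)_x\times Y$ it has the form
$$
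g=\frac{dx^2+k(x^2)}{x^2},
$$
with $k(\mu)$ a smooth family of metrics on $Y$. We say that $g$ has {\em analytic ends} if $Y$ is real analytic and $k$ is jointly analytic on $[0,a_0^2)_\mu\times Y$, including at $\mu=0$. We call $g$ {\em analytic} if in addition the analytic structure of the collar extends to $X$ and $g$ is analytic there. All convex cocompact hyperbolic manifolds of infinite volume are analytic in this sense, as one sees by starting from an analytic metric in the conformal infinity.

Put $\nu=(n-1)/2$ and $P=\Delta_g-\nu^2$. By Mazzeo and Melrose \cite{MM} and Guillarmou \cite{Gu}, the resolvent $\cR(\sigma)=(P-\sigma^2)^{-1}$ continues meromorphically from $\im\sigma>0$ to $\Cx$. Its poles are the resonances. We write $N(r,R)$ for their number, with multiplicity, in
$$
r\leq|\re\sigma|\leq 2r,\qquad \im\sigma\geq -R.
$$
For fixed $R$, Vasy \cite{Vasy:AH} showed that $N(r,R)=0$ for large $r$ if $g$ is non-trapping, and Datchev and Dyatlov \cite{DD} proved a fractal upper bound if the trapped set is hyperbolic. At the other extreme, J\'ez\'equel \cite{Je} proved that for analytic ends a disc of radius $r$ contains $O(r^n)$ resonances. That bound does not see the dynamics.

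For analytic problems with Euclidean or conic ends, complex scaling and its microlocal versions also cover the range between these extremes. Resonance-free regions go back to Helffer and Sj\"ostrand \cite{HS}, and fractal bounds to Sj\"ostrand \cite{Sj} and Wunsch and Zworski \cite{WZ}. In constant curvature, fractal bounds were obtained for surfaces by Zworski \cite{Zw}, who separated variables in the ends, and for Schottky quotients by Guillop\'e, Lin and Zworski \cite{GLZ}, who used transfer operators. Neither structure is available for a general analytic end. Our main result needs no such structure.

\begin{thm*}(The complete statements are Theorems~\ref{thm:double} and \ref{thm:main}.)
Suppose that $g$ has analytic ends. There is an elliptic second order differential operator $\hat P$ on the double of $X_0$ such that, for $\sigma\notin i\ZZ$, the algebraic multiplicity of $\sigma^2$ as an eigenvalue of $\hat P$ is the sum of the multiplicities of $\sigma$ and $-\sigma$ as resonances.

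Suppose that $g$ is analytic, with trapped set $K$ in the unit sphere bundle.
\begin{enumerate}
\item If $K=\emptyset$, then some sector $|\im\sigma|\leq\theta_0|\re\sigma|$ contains only finitely many resonances. For $\chi\in C_c^\infty(X)$ and large $\sigma$ in a possibly smaller sector,
$$
\|\chi\cR(\sigma)\chi\|_{L^2\to L^2}\leq C|\sigma|^{-1}e^{T|\im\sigma|}.
$$
\item If $K$ is hyperbolic, of upper Minkowski dimension less than $2\delta+1$, then
\begin{equation}\label{eq:intro-fractal}
N(r,R)\leq C\,r^{1+\delta}R^{\,n-1-\delta},\qquad 1\leq R\leq r.
\end{equation}
For every convex cocompact $\Gamma\backslash\HH^n$ this holds with $\delta$ equal to the dimension of the limit set.
\item If $K$ has measure zero, then $\limsup_{r\to\infty}r^{-n}N(r,\theta r)\to0$ as $\theta\to0$, at a rate controlled by the classical escape of volume.
\end{enumerate}
\end{thm*}

For $R=1$, \eqref{eq:intro-fractal} is the bound of \cite{DD} summed over unit windows, and for $R=r$ it is the bound of \cite{Je}. Both exponents are attained in examples; see Remark~\ref{rem:sharp}. We use analyticity throughout, and we prove no lower bounds on $N(r,R)$.

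The construction rests on a symmetry. The operator $P$ is invariant under $x\mapsto-x$, and an outgoing solution has the form $x^{\nu-i\sigma}F(x^2,y)$. If $F$ is analytic, we can continue this solution from $x>0$ to $x<0$ through $\im x<0$. It arrives as its own mirror image, multiplied by
\begin{equation}\label{eq:omega}
\omega(\sigma)=e^{-i\pi\nu}e^{-\pi\sigma}.
\end{equation}
An incoming solution acquires the factor $\omega(-\sigma)$ instead. The path avoids $x=0$, so $P$ is elliptic along it. This contour is known in physics at black hole horizons, as the double cone of Saad, Shenker and Stanford \cite{SSS}. It is argued in \cite[Appendix~E]{BCM} and \cite{CIM} that it selects quasinormal modes. Theorem~\ref{thm:double} is a rigorous counterpart of that observation, without symmetry assumptions and with multiplicities.

At high energy the factor $\omega(\sigma)$ is exponentially small, uniformly in a sector around the positive real axis. We may therefore stop just inside the second half and use the reflection law as an almost perfectly absorbing boundary condition. We let $P$ act on weighted spaces of holomorphic functions on a tube around the contour. Over $X$ this is a deformation of the Grauert tube, and the weight contains an escape function, as in \cite{HS, Sj}. Two integrations by parts make the problem accretive modulo a trace class operator. Accretivity gives a determinant of modulus at most one, and this is why a single argument covers all depths $R$.

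Section~\ref{sec:notation} collects the results which we quote. Section~\ref{sec:double} constructs the operator $\hat P$, the tube and the weight. Section~\ref{sec:estimates} contains the estimates on the tube, and Section~\ref{sec:results} draws the conclusions for resonances and the resolvent.

\section{Notation and background}\label{sec:notation}
In the collar, with $\mu=x^2$ and $J=\pa_\mu\log\det k$, we have
\begin{equation}\label{eq:P}
P=-(x\pa_x-\nu)^2-x^2J\,x\pa_x+x^2\Delta_k.
\end{equation}
Hence $P_\sigma=x^{-\nu+i\sigma-2}(P-\sigma^2)x^{\nu-i\sigma}$ is given by
$$
P_\sigma=-4\mu\pa_\mu^2-4(1-i\sigma)\pa_\mu+\Delta_k-J(2\mu\pa_\mu+\nu-i\sigma).
$$

We take two facts from \cite{Vasy:AH}; see also \cite[Chapter~5]{DZ}. First, for $f\in C_c^\infty(X)$ we have in the collar
\begin{equation}\label{eq:outgoing}
\cR(\sigma)f=x^{\nu-i\sigma}F_\sigma(x^2,y).
\end{equation}
Here, locally in $\sigma$, the function $F_\sigma$ extends to a two-sided neighborhood of $\mu=0$ as a meromorphic family of smooth solutions of $P_\sigma F_\sigma=0$. Second, if $g$ is non-trapping and $\chi\in C_c^\infty(X)$, then
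\begin{equation}\label{eq:nontrap}
\|\chi\cR(\sigma)\chi\|_{L^2\to L^2}\leq C|\re\sigma|^{-1},\qquad \im\sigma\geq0,\ |\re\sigma|\gg1.
\end{equation}
(For $\im\sigma\geq1/4$ this follows from the spectral theorem.)

For $\sigma_0\neq0$ the operator $\Pi=-(2\pi i)^{-1}\oint_{\sigma_0}\cR(\sigma)\,2\sigma\,d\sigma$ has finite rank and a symmetric Schwartz kernel. Its range $E(\sigma_0)$ is the space of generalized resonant states, and $\dim E(\sigma_0)$ is the multiplicity. The operator $P-\sigma_0^2$ is nilpotent on $E(\sigma_0)$. Let $S$ be the square root of $P|_{E(\sigma_0)}$ with spectrum $\{\sigma_0\}$. Since $(P-\sigma^2)\cR(\sigma)=\Id$,
\begin{equation}\label{eq:calculus}
-\frac1{2\pi i}\oint_{\sigma_0}\phi(\sigma)\cR(\sigma)\,2\sigma\,d\sigma=\phi(S)\Pi
\end{equation}
for $\phi$ holomorphic near $\sigma_0$. By symmetry of the kernel and unique continuation, $E(\sigma_0)=\Pi\, C_c^\infty(O)$ for any non-empty open $O\subset X$. Resonances are symmetric under $\sigma\mapsto-\bar\sigma$, and those with $\im\sigma>0$ are purely imaginary.

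Besides analytic elliptic regularity, we use three results on analytic equations.
\begin{itemize}
\item[(A)] Consider $\mu D_\mu^2+a(\mu,y)D_\mu+Q(\mu,y,D_y)$ with analytic coefficients, where $Q$ is elliptic of second order in $y$ with real principal symbol. If $u$ is smooth near a point of $\mu=0$ and its image is analytic there, then $u$ is analytic near that point. This is \cite[Theorem~1]{GZ}, which extends a result of Zuily \cite{Zu}.
\item[(B)] Let $L$ be a differential operator with holomorphic coefficients and let $u$ be holomorphic in an open set $Z$. Suppose that $\pa Z$ is $C^1$ and non-characteristic at $\zeta$, and that $Lu$ extends holomorphically across $\zeta$. Then so does $u$. This is Zerner's theorem \cite[Theorem~9.4.7]{Ho}.
\item[(C)] If the restriction of such an $L$ to a smooth maximally totally real submanifold is elliptic, then its null solutions on the submanifold extend holomorphically to a neighborhood \cite[Section~3]{SZ}.
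\end{itemize}

Let $\varphi_t$ be the geodesic flow on the unit sphere bundle $SX$, and let $\sX$ be its generator. For small $a_1>0$, a geodesic with $x\leq a_1$ and $\dot x\leq0$ at some time has $x$ strictly decreasing to $0$ from then on. We fix such an $a_1$ and call $X\setminus\{x<a_1\}$ the {\em core}. A geodesic which leaves the core never returns. The trapped set $K$ consists of the orbits which are bounded in both time directions. It is compact and lies over the interior of the core.

Let $\cV(t)$ be the Liouville measure of the set of $v$ whose geodesic stays in the core during $[0,t]$. If $K\neq\emptyset$, put
$$
\lambda_{\max}=\limsup_{t\to+\infty}\,t^{-1}\log\sup\|d\varphi_t(v)\|,
$$
with the supremum taken over the same set. We call $K$ {\em hyperbolic} if over $K$ there is a continuous invariant splitting $T(SX)=\RR\sX\oplus E^s\oplus E^u$, with $E^s$ and $E^u$ uniformly exponentially contracted in forward and backward time respectively.

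Finally we recall Grauert tubes \cite{GuSt, LS}. Let $p$ be the principal symbol of the Laplacian of an analytic metric, continued holomorphically. Near the real domain in the complexification, each non-real point is uniquely of the form $\gamma_v(-is)$. Here $s>0$ is small and $\gamma_v$ is the geodesic with unit initial vector $v$. The function $\rho=s^2$ is smooth, being equal to $-\frac14\operatorname{dist}^2(\zeta,\bar\zeta)$. The holomorphic metric takes the $(1,0)$-form $\pa\rho$ to the vector $is\gamma_v'(-is)$. In particular
\begin{equation}\label{eq:eikonal}
p(\pa\rho)=-\rho.
\end{equation}
The construction is local. It depends smoothly on parameters and is uniform over compact families of analytic metrics.

\section{The complex double}\label{sec:double}

\subsection{From the Laplacian to an elliptic problem}
Assume that $g$ has analytic ends, and let $\iota(x,y)=(-x,y)$. We first need domains of holomorphy which do not depend on $\sigma$.

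\begin{lemma}\label{lem:extend}
\textup{(i)} Let $0<b<a_0$. There is an $\iota$-invariant complex neighborhood $\cU$ of $(-b,b)\times Y$ with the following property. If $f\in C_c^\infty(X)$ vanishes in $x<b$, then all Laurent coefficients of $F_\sigma(x^2,y)$, at any $\sigma_0\in\Cx$, extend holomorphically to $\cU$.

\textup{(ii)} Let $g$ be analytic on an open set $O\subset X$. Then $O$ has a complex neighborhood $O^{\Cx}$ to which all solutions of $(P-\sigma^2)^ju=0$ on $O$ extend, for all $\sigma$ and $j$. For $j=1$ we have $|u|\leq Ce^{|\sigma|}\|u\|_{L^2(O)}$ on compact subsets of $O^{\Cx}$.
\end{lemma}

\begin{proof}
The Laurent coefficients satisfy $P_{\sigma_0}F_j=-(\pa_\sigma P_\sigma)F_{j-1}$. By (A), ellipticity in $\mu>0$ and induction, they are analytic near $[0,b^2)\times Y$.

Work in an analytic chart of $Y$. Let $\beta\geq0$ be a smooth function of $(\re\mu,\re y)$, compactly supported in the chart and in $|\re\mu|<b^2$. Put
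$$
I(\mu,y)=\big(|\im\sqrt\mu|^4+|\im y|^4\big)^{1/4},\qquad Z_s=\{I<s\beta\}.
$$
Since $|\im\sqrt\mu|^4=(|\mu|-\re\mu)^2/4$, the function $I$ is $C^1$ where it is positive. Its zeros are the real points with $\mu\geq0$.

For $s\leq s_0$, with $s_0$ depending only on $k$ and $\beta$, the boundary of $Z_s$ is non-characteristic wherever $I>0$. Indeed, at $\mu\neq0$ we may use $x=\sqrt\mu$ as a coordinate. The principal symbol of $P_\sigma$ is then $\xi^2+|\eta|_k^2$, which is within $O(s)$ of a real positive definite form. The covector $i\pa(I-s\beta)$ is within $O(s)$ of a real covector of length comparable to $1$. At $\mu=0$ the symbol is $|\eta|^2_k$, and the same reasoning applies to the $y$-component of the covector.

Now $F_j$ is holomorphic near the real points of $\supp\beta$ with $\mu\geq0$, hence on $Z_s$ for small $s$. Suppose that $F_{j-1}$ is holomorphic on $Z_{s_0}$ and $F_j$ on $Z_s$, with $s<s_0$. By (B), $F_j$ extends to a neighborhood of $\overline{Z_s}$, so $s$ can be increased. Thus every $F_j$ extends to $Z_{s_0}$. A locally finite cover by sets $\{\beta>0\}$ gives (i).

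The first claim of (ii) is proved in the same way, with $I=|\im\zeta|$ in a chart. The argument also applies to the elliptic operator $P-\pa_t^2$ on $O\times(-1,1)_t$. On its $L^2$ null space the extension map is continuous, by the closed graph theorem. Apply this to $e^{\sigma t}u$ and shrink $O^{\Cx}$.
\end{proof}

On $\cU'=\cU\setminus\{x\in i[0,\infty)\}$ we use the branch $-3\pi/2<\arg x<\pi/2$. For $f$ as in the lemma and $\sigma$ not a resonance, \eqref{eq:outgoing} extends $u=\cR(\sigma)f$ to $\cU'$. Since $\log x=\log(-x)-i\pi$ for $\re x<0$,
\begin{equation}\label{eq:reflect}
u=\omega(\sigma)\,u\circ\iota\quad\text{in }\re x<0,
\end{equation}
with $\omega$ as in \eqref{eq:omega}. The same identity holds for Laurent series at any $\sigma_0\neq0$. Taking residues and using \eqref{eq:calculus}, we see that each $e\in E(\sigma_0)$ extends to $\cU'$, and
\begin{equation}\label{eq:reflect-res}
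e=(\omega(S)e)\circ\iota\quad\text{in }\re x<0.
\end{equation}

Let $M=X^+\cup Y\cup X^-$ be the double of $X_0$, with coordinate $t=\pm x$ on the collar of $X^\pm$. Choose $0\leq\psi_0\in C_c^\infty((-b,b))$ with $\psi_0(0)>0$. For small $\ep_0>0$ the contour
$$
x(t)=t-i\ep_0\psi_0(t)
$$
embeds $(-b,b)_t\times Y$ in $\cU'$. Define $\hat P$ on this set by restricting \eqref{eq:P} to the contour, and elsewhere on $X^\pm$ by $\hat P=P$. The two definitions match because \eqref{eq:P} is invariant under $\iota$. On the contour the principal symbol is
$$
x(t)^2\big(x'(t)^{-2}\xi^2+|\eta|^2_{k(x(t)^2)}\big).
$$
The first factor never vanishes, and for small $\ep_0$ the second has positive real part off the zero section. So $\hat P$ is elliptic.

Write $X_b=X\setminus\{x\leq b\}$. We regard functions on $X_b^+\cup X_b^-$ as pairs of functions on $X_b$.

\begin{thm}\label{thm:double}
The operator $\hat P$ has discrete spectrum. Let $\cG(\sigma)$ be the $2\times2$ matrix obtained by restricting the kernel of $(\hat P-\sigma^2)^{-1}$ to $X_b^+\cup X_b^-$ in both variables. Then, as meromorphic families of operators on $X_b$,
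\begin{equation}\label{eq:images}
\cG(\sigma)\begin{pmatrix}1&1\\ \omega(\sigma)&\omega(-\sigma)\end{pmatrix}
=\begin{pmatrix}1&1\\ \omega(\sigma)&\omega(-\sigma)\end{pmatrix}
\begin{pmatrix}\cR(\sigma)&0\\0&\cR(-\sigma)\end{pmatrix}.
\end{equation}
For $\sigma_0\notin i\ZZ$, the algebraic multiplicity of $\sigma_0^2$ as an eigenvalue of $\hat P$ equals $\dim E(\sigma_0)+\dim E(-\sigma_0)$.
\end{thm}

\begin{proof}
The density $x^{-n}(\det k)^{1/2}\,dx\,dy$ continues along the contour. It gives a nowhere vanishing complex density on $M$, equal to $(\pm1)^n|dg|$ on $X_b^\pm$. For the associated bilinear pairing $\hat P$ is its own transpose, so $\hat P-\sigma^2$ has index zero. By (C), the identity theorem and induction, a generalized eigenfunction which vanishes on $X_b^+\cup X_b^-$ vanishes on $M$.

Suppose that $\pm\sigma$ are not resonances, and let $f\in C_c^\infty(X_b)$. By \eqref{eq:reflect}, the continuation of $\cR(\pm\sigma)f$ along the contour matches $\omega(\pm\sigma)\cR(\pm\sigma)f$ on $X^-$. We get smooth functions $u_\pm$ on $M$ with
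$$
(\hat P-\sigma^2)u_\pm=(f,\omega(\pm\sigma)f).
$$
The scalar matrix in \eqref{eq:images} has determinant $2e^{-i\pi\nu}\sinh\pi\sigma$. So if $\sigma\notin i\ZZ$, the range of $\hat P-\sigma^2$ contains $C_c^\infty(X_b^+\cup X_b^-)$. An element of the kernel annihilates the range and is therefore zero. Thus $\hat P-\sigma^2$ is invertible. This proves discreteness and \eqref{eq:images}.

The Riesz projection at $\sigma_0^2$ has a symmetric kernel. By the first paragraph, its rank is unchanged by restriction to $X_b^+\cup X_b^-$ in either variable. Let $S_\pm$ be the operator $S$ on $E(\pm\sigma_0)$, and put
$$
\cE_\pm=\{(e,\omega(S_\pm)e):\ e\in E(\pm\sigma_0)\}.
$$
By \eqref{eq:images} and \eqref{eq:calculus}, the range of the restricted projection lies in $\cE_++\cE_-$. Conversely, the residues of $2\sigma\cG(\sigma)(f,\omega(\pm\sigma)f)$ at $\sigma_0$ are restrictions of generalized eigenfunctions, and they fill $\cE_\pm$. On $E(\sigma_0)\cap E(-\sigma_0)$ we have $S_-=-S_+$. So an element of $\cE_+\cap\cE_-$ has $\sinh(\pi S_+)e=0$, which forces $e=0$.
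\end{proof}

\subsection{Local dynamics near the trapped set}
The dynamics enters our estimates only through a function of the following kind. Such functions were introduced for hyperbolic sets in \cite{Sj}.

\begin{Def}
A real $C^{1,1}$ function $G_K$ on a neighborhood of $K$ in $SX$ is {\em admissible} if $m=\sX G_K$ is positive off $K$ and $|dG_K|^2\leq Cm$.
\end{Def}

We write $\vol\{m\leq\theta\}$ for the measure of the sublevel set within this neighborhood. If $K=\emptyset$, we take the neighborhood to be empty.

\begin{lemma}\label{lem:general}
If $K\neq\emptyset$ and $\lambda>\lambda_{\max}$, there is an admissible function with $\vol\{m\leq\theta\}\leq\cV(\lambda^{-1}\log(1/\theta))$ for $0<\theta<1$.
\end{lemma}

\begin{proof}
Let $f\in C^\infty(SX;[0,1])$ vanish near $K$, with $1-f$ compactly supported over the interior of the core. Over that interior put
$$
\phi_\pm=\int_0^\infty e^{-2\lambda t}f\circ\varphi_{\pm t}\,dt.
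$$
Derivatives of the integrand are non-zero only for orbit segments in the core. Take $\lambda_{\max}<\lambda'<\lambda$. On these segments $\|d\varphi_t\|\leq Ce^{\lambda'|t|}$. The chain rule for a composition of time one maps then gives
$$
\|d^2\varphi_t\|\leq C\sum_{0\leq j\leq|t|}e^{\lambda'(|t|-j)}e^{2\lambda'j}\leq Ce^{2\lambda'|t|}.
$$
So $\phi_\pm$ are $C^2$. As they are non-negative, $|d\phi_\pm|^2\leq C\phi_\pm$ near $K$.

We have $\pm\sX\phi_\pm=2\lambda\phi_\pm-f$. Hence $G_K=\phi_+-\phi_-$ is admissible near $K$, with $m=2\lambda(\phi_++\phi_-)$. If the geodesic leaves the core at a time in $(-T,T)$, then $m>e^{-2\lambda T}$. By invariance of the Liouville measure, $\vol\{m\leq e^{-2\lambda T}\}\leq\cV(2T)$.
\end{proof}

\begin{lemma}\label{lem:hyperbolic}
If $K$ is hyperbolic, there is an admissible function with $m\geq c\,d_K^2$, where $d_K$ is the distance to $K$.
\end{lemma}

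\begin{proof}
We claim that for every $A$ there is $T$ such that, near $K$,
\begin{equation}\label{eq:repel}
\max_\pm d_K\circ\varphi_{\pm T}\geq A\,d_K.
\end{equation}
If this fails for a given $T$, there are $v_j\to v_0\in K$ and $w_j^\pm\in K$ such that $d_j=d_K(v_j)>0$ and $d(\varphi_{\pm T}v_j,\varphi_{\pm T}w_j^\pm)<Ad_j$. Then $d(v_j,w_j^\pm)=O(d_j)$. The local weak stable manifold of $w_j^+$ meets the local unstable manifold of $w_j^-$ at a point $w_j$ within $O(d_j)$ of $v_j$. This point is trapped in both directions, so it is in $K$.

In normal coordinates at $v_0$, pass to limits
$$
\xi=\lim(v_j-w_j)/d_j,\qquad \xi^\pm=\lim(v_j-w_j^\pm)/d_j.
$$
Then $\xi-\xi^+\in\RR\sX\oplus E^s$, $\xi-\xi^-\in E^u$ and $|d\varphi_{\pm T}\xi^\pm|\leq A$. So the stable and unstable components of $\xi$ have length at most $CAe^{-cT}$, with $C,c$ independent of $T$. On the other hand the orbit of $w_j$ lies in $K$, so $\xi$ has distance at least $1$ from $\RR\sX$. For large $T$ this is a contradiction, which proves \eqref{eq:repel}.

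Let $f$ be the square of a regularized distance to $K$ \cite[Chapter~VI, \S2]{St}. It is $C^{1,1}$ and comparable to $d_K^2$, and $|df|\leq Cd_K$. Put
$$
G_K=\int_0^T(f\circ\varphi_t-f\circ\varphi_{-t})\,dt.
$$
Then $|dG_K|\leq Cd_K$. If $A$ is large, $m=f\circ\varphi_T+f\circ\varphi_{-T}-2f\geq f$ near $K$.
\end{proof}

\subsection{The tube near infinity}\label{subsec:tube}
From now on $g$ is analytic. Then $M$ is an analytic manifold, on which we use $x$ as a signed coordinate across $Y$. We identify $X$ with $X^+$. The operator $P$ extends holomorphically to a complexification $M^{\Cx}$, with principal symbol $p$. For a real function $\Phi$ put
$$
q[\Phi]=p\big(\tfrac2i\pa\Phi\big).
$$
This will be the symbol of $h^2P$ on holomorphic functions with weight $e^{-2\Phi/h}$. We want $q[\Phi]\neq1$ away from the trapped set. The construction uses small parameters $a,\ep,\tau$, chosen in this order, with $8a<a_1$.

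We start with the Grauert tube $\{\rho<\ep^2\}$ of $g$ and the weight
$$
\Phi_0=-\ep\log\varrho_0,\qquad\varrho_0=1-\rho/\ep^2.
$$
By \eqref{eq:eikonal}, $q_0=q[\Phi_0]=4(1-\varrho_0)/\varrho_0^2$. The set $\Sigma=\{q_0=1\}$ is a level set of $\rho$. We identify it with $SX$ by the coordinates $(v,s)$ of Section~\ref{sec:notation}, so that $K\subset\Sigma$.

The vector dual to $\frac2i\pa\Phi_0$ is $q_0^{1/2}\gamma_v'(-is)$. Differentiation along $\gamma_v'$ is $\frac12(\sX+i\pa_s)$. For real $G$ this gives
\begin{equation}\label{eq:variation}
q[\Phi_0+\tau G]=q_0+2\tau q_0^{1/2}(\pa_sG-i\sX G)+\tau^2p\big(\tfrac2i\pa G\big).
\end{equation}

Next we lead the tube around $x=0$. On $(-4a,4a)_t\times Y$ consider the metric
$$
g_\tau=\frac{dt^2+k(t^2)}{t^2+\tau^2}.
$$
Let $\rho_\tau$ be its Grauert function, regarded as a function of $(x,y)$ through $t=x+i\tau$. Put $\ell=((\re x)^2+\tau^2)^{1/2}$. After dilating coordinates by $\ell^{-1}$ around any real point, the metrics $g_\tau$ belong to a compact family of analytic metrics. Hence $\rho_\tau$ is defined for $|\im(t,y)|<c\ell$, and uniformly in $\tau$
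\begin{equation}\label{eq:uniform}
\rho_\tau\asymp\ell^{-2}|\im(t,y)|^2,\qquad \ell\,|\pa\rho_\tau|\leq C\rho_\tau^{1/2}.
\end{equation}
The same rescaling shows that $\rho$ is defined on a tube of uniform radius. Away from $\re x=0$, the function $\rho_\tau$ is smooth up to $\tau=0$. Its value at $\tau=0$ is $\rho$ for $\re x>0$ and $\rho\circ\iota$ for $\re x<0$.

Let $\chi_1=\chi_1(\re x)$ be a cutoff equal to $1$ for $\re x\leq a$ and to $0$ for $\re x\geq2a$. Let $\vartheta=\vartheta(\re x/\tau)$ be smooth with values in $[1,4]$, equal to $1$ for $\re x\geq\tau/4$ and to $4$ for $\re x\leq-\tau/4$. Define
$$
\varrho_\tau=1-\ep^{-2}\big(\chi_1\vartheta\rho_\tau+(1-\chi_1)\rho\big),\qquad \Phi_\tau=-\ep\log\varrho_\tau,
$$
$$
\Omega=\{\varrho_\tau>0,\ \re x>-2a\},\qquad\Omega_-=\Omega\cap\{\re x<-a\}.
$$
Here and below, points near $X^+$ outside the collar count as having large $\re x$. Thus $\Omega$ is relatively compact and contains $X_{2a}$. The factor $\vartheta$ halves the radius of the tube on the negative side, so that the mirror image of $\Omega_-$ fits inside $\Omega$.

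We take $\ep$ so small that $|\im t|\leq\ell/10$ on $\overline\Omega\cap\{\re x\leq a\}$. In particular $\overline\Omega$ avoids the cut $x\in i[0,\infty)$.

\begin{lemma}\label{lem:collar}
For small $a,\ep,\tau$ we have, on $\overline\Omega\cap\{\re x\leq a\}$,
$$
\varrho_\tau^2\,q[\Phi_\tau]=4\vartheta(1-\varrho_\tau)\,w,
$$
where $\pm\im w\leq-c\tau/\ell$ for $\pm\re x\geq\tau/4$, and $\re w\leq-c$ for $|\re x|\leq\tau/4$. Consequently $\varrho_\tau^2(q[\Phi_\tau]-1)$ has no zeros on this set.
\end{lemma}

\begin{proof}
We compare $p=x^2(\xi^2+|\eta|^2_{k(x^2)})$ with the symbol $(t^2+\tau^2)(\xi^2+|\eta|^2_{k(t^2)})$ of $g_\tau$. Note that $x^2-t^2=O(\tau\ell)$ and $\ell\rho_\tau|\pa\vartheta|\leq C\ep\rho_\tau^{1/2}$. So \eqref{eq:eikonal} for $g_\tau$ and \eqref{eq:uniform} give $p(\pa(\vartheta\rho_\tau))=-\vartheta^2\rho_\tau w$, with
$$
w=\frac{t-i\tau}{t+i\tau}+O(\tau\ell)+O(\ep)\mathbf 1_{\{|\re x|<\tau/4\}}.
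$$
This is the stated identity. Moreover
$$
\frac{t-i\tau}{t+i\tau}=\frac{|t|^2-\tau^2-2i\tau\re x}{|t+i\tau|^2},\qquad |t+i\tau|\asymp\ell.
$$
This main term satisfies the stated inequalities. Since $\ell\leq3a$, the errors are absorbed when $a$ and $\ep$ are small. Finally $w\notin[0,\infty)$, so $4\vartheta(1-\varrho_\tau)w\neq\varrho_\tau^2$.
\end{proof}

\subsection{Global behavior of the symbol}
On $\Sigma\simeq SX$ define the smooth function
$$
m_0=-\tfrac12\im\pa_\tau q[\Phi_\tau]\big|_{\tau=0}.
$$
For small $\ep$, the value of $\re x$ at a point of $\Sigma$ over the collar is within a factor $2$ of the value of $x$ at its base point. Hence $m_0$ is supported over $x\leq4a$. By Lemma~\ref{lem:collar}, $m_0\geq c/x$ over $x\leq a/2$. We complete this positivity by a standard escape function construction; compare \cite[Appendix]{GS}.

\begin{lemma}\label{lem:escape}
If $G_K$ is admissible, there is a compactly supported $G\in C^{1,1}(SX)$, equal to $G_K$ near $K$, with $m_0+\sX G>0$ on $SX\setminus K$.
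\end{lemma}

\begin{proof}
Let $G_1$ be $G_K$ multiplied by a cutoff which is $1$ near $K$ and is supported over the core. The set $A$ of points of $SX\setminus K$ where $m_0+\sX G_1\leq0$ is compact.

Each $v\in A$ escapes as $t\to\pm\infty$ for at least one sign. Take a bump function $f_v\geq0$ with $f_v(v)>0$ whose support escapes in that direction, and put
$$
G_v=\pm\int_0^\infty f_v\circ\varphi_{\mp t}\,dt.
$$
By convexity near infinity, $\supp f_v$ leaves every compact set for good in finite time. So $G_v$ is smooth and bounded, vanishes near $K$, and satisfies $\sX G_v=f_v$. A large multiple $G_2$ of a finite sum of such functions satisfies $m_0+\sX(G_1+G_2)>0$ off $K$.

Finally multiply $G_2$ by a cutoff function of $x/\delta_1$ which vanishes for $x\leq\delta_1$ and equals $1$ for $x\geq2\delta_1$. As $|\sX\log x|\leq1$, the derivative of the cutoff contributes a term bounded independently of $\delta_1$. For small $\delta_1$ this term is dominated by $m_0\geq c/x$.
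\end{proof}

Extend $G$ to the tube by multiplying it by a cutoff in $s\in(0,\ep)$ which equals $1$ near $\Sigma$. Near $K$ regard $m$ as a function independent of $s$. Our weight is
$$
\Phi=\Phi_\tau+\tau G=-\ep\log\varrho,\qquad\varrho=\varrho_\tau e^{-\tau G/\ep},\qquad q=q[\Phi].
$$
The function $\varrho$ is $C^{1,1}$, and $\varrho^2q=-4\ep^2p(\pa\varrho)$ is continuous on $\overline\Omega$.

\begin{prop}\label{prop:weight}
For every sufficiently small $a$, one can fix $\ep$ and $\tau$ so that the following hold.
\begin{enumerate}
\item $\overline\Omega\subset\cU'\cup X^{\Cx}$, with the domains of Lemma~\ref{lem:extend} for $b=8a$ and $O=X$.
\item $\iota\overline{\Omega_-}\subset\Omega\cap\{a/2<x<3a\}^{\Cx}$. Moreover $\Phi\leq1$ on $\iota\Omega_-$ and $\Phi\geq0$ on $\Omega_-$.
\item There are $c,c_0>0$, $\alpha\in C^\infty(\overline\Omega)$ and $\psi\in C_c^\infty(\Omega;[0,1])$ supported near $K$, such that for $|z-1|\leq c_0$
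\begin{equation}\label{eq:symbol}
\re\big(\alpha\varrho^2(q-z)\big)\geq\psi\varrho^2(\tau m+\im z)+c(1-\psi)\quad\text{on }\overline\Omega.
\end{equation}
If $K=\emptyset$, then $\psi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\overline\Omega$ is within $O(\ep+\tau)$ of the real domain and avoids the cut, which gives (i). As $\tau\to0$, the set $\iota\overline{\Omega_-}$ tends to $\{\rho\leq\ep^2/4,\ a\leq\re x\leq2a\}$, on which $\Phi_0\leq\ep\log(4/3)$. Also $G=0$ on $\Omega_-$. This gives (ii).

On a fixed neighborhood $W$ of $K$ we have $\Phi=\Phi_0+\tau G_K$ and $q_0^{1/2}\geq3/4$. By \eqref{eq:variation} and admissibility,
\begin{equation}\label{eq:near-K}
\im q\leq-\tfrac32\tau m+C\tau^2m\leq-\tau m\quad\text{on }W
\end{equation}
for small $\tau$. At points of $W$ where $m=0$ we have $dG=0$, so $q=q_0$. Thus $q\neq1$ on $W\setminus K$.

We claim that $\varrho^2(q-1)$ has no zeros on $\overline\Omega\setminus W$. Choose $0<\delta_2<a$ so that $G$ is supported in $\re x>\delta_2$. For $\re x\leq\delta_2$ the claim is Lemma~\ref{lem:collar}. For $\re x\geq\delta_2$,
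$$
\varrho^2(q-1)=4(1-\varrho_0)-\varrho_0^2+O(\tau),
$$
so any zeros are within $O(\tau)$ of $\Sigma$. At such points
$$
\im q=-2\tau\big((m_0+\sX G)|_\Sigma+o(1)\big),\qquad\tau\to0.
$$
Outside $W$ this is negative, by Lemma~\ref{lem:escape} and compactness. The claim follows, and we now fix $\tau$.

Take $\psi$ supported in $W$ and equal to $1$ near $K$. On $\supp(1-\psi)$ the function $\varrho^2(q-1)$ is continuous and non-zero. A close smooth approximation $\alpha_1$ of its complex conjugate therefore satisfies $\re(\alpha_1\varrho^2(q-z))\geq c$ there, for $z$ near $1$. By \eqref{eq:near-K}, the function $\alpha=i\psi+(1-\psi)\alpha_1$ satisfies \eqref{eq:symbol}.
\end{proof}

\section{Estimates on the tube}\label{sec:estimates}
The objects of Proposition~\ref{prop:weight} are now fixed, and constants may depend on them.

\subsection{A positivity estimate}
For small $h>0$ let $\cH$ be the Hilbert space of holomorphic functions on $\Omega$ with
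$$
\|u\|^2=\int_\Omega|u|^2\,dV_h<\infty,\qquad dV_h=e^{-2\Phi/h}\,dV=\varrho^{2\ep/h}\,dV.
$$
Here $dV$ is a smooth positive density on $M^{\Cx}$. By Proposition~\ref{prop:weight}(i), every space $E(\sigma_0)$ embeds in $\cH$.

Let $\chi_0=\chi_0(\re x)$ take values in $[0,1]$, equal $1$ for $\re x\geq-a$, and vanish near $\re x=-2a$. For $|z-1|\leq c_0$, where we may assume $c_0\leq1/2$, put $\sigma=z^{1/2}/h$. Define $B(z)$ on $\cH$ by
\begin{equation}\label{eq:B}
\langle B(z)u,v\rangle=\int_\Omega\chi_0\alpha\varrho^2(h^2P-z)u\cdot\bar v\,dV_h
+\int_{\Omega_-}\big(u-\omega(\sigma)\,u\circ\iota\big)\bar v\,dV_h.
\end{equation}
The first term encodes the equation and the second the reflection law.

Cauchy estimates on balls of radius $c\varrho$ show that $\chi_0\varrho^2P:\cH\to L^2(dV_h)$ is bounded for each $h$. By Proposition~\ref{prop:weight}(ii),
\begin{equation}\label{eq:small}
\|\omega(\sigma)\,u\circ\iota\|_{L^2(\Omega_-,dV_h)}\leq Ce^{-\pi\re\sigma+1/h}\|u\|\leq Ce^{-1/h}\|u\|.
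\end{equation}
So $B(z)$ is a holomorphic family of bounded operators.

\begin{prop}\label{prop:positive}
For $u\in\cH$ and $|z-1|\leq c_0$,
\begin{equation}\label{eq:positive}
\re\langle B(z)u,u\rangle\geq\int_\Omega\big(\psi\varrho^2(\tau m+\im z)+c(1-\psi)-Ch\big)|u|^2\,dV_h.
\end{equation}
\end{prop}

\begin{proof}
We use the usual replacement of an operator by its symbol in a weighted holomorphic space, as in \cite{Sj}. The operator $P$ involves only holomorphic derivatives, and these annihilate $\bar u$. Hence
$$
\int\chi_0\alpha\varrho^2\,h^2Pu\cdot\bar u\,dV_h=\int|u|^2\,h^2P^t\big(\chi_0\alpha\varrho^{2+2\ep/h}\big)\,dV,
$$
where $P^t$ is the transpose with respect to $dV$. To justify this, insert a cutoff function of $\varrho/\delta_3$ which vanishes near $\varrho=0$. The terms in which it is differentiated are bounded by $C_h\int_{\varrho<2\delta_3}|u|^2\,dV_h$, which tends to $0$ with $\delta_3$.

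Since $\varrho\in C^{1,1}$, we have almost everywhere on $\Omega$, with a uniform error,
$$
h^2P^t\big(\chi_0\alpha\varrho^{2+2\ep/h}\big)=\big(-4\ep^2\chi_0\alpha\,p(\pa\varrho)+O(h)\big)\varrho^{2\ep/h}.
$$
The main term in the bracket is $\chi_0\alpha\varrho^2q$. Together with \eqref{eq:small}, this gives
$$
\langle B(z)u,u\rangle=\int_\Omega\big(\chi_0\alpha\varrho^2(q-z)+\mathbf 1_{\Omega_-}\big)|u|^2\,dV_h+O(h)\|u\|^2.
$$
We have $\chi_0=1$ off $\Omega_-$ and $\psi=0$ on $\Omega_-$. So \eqref{eq:symbol}, with $c\leq1$, finishes the proof.
\end{proof}

\subsection{Counting}

\begin{prop}\label{prop:count}
For every admissible function there are $C,\theta_0>0$ such that
$$
N(r,R)\leq Cr^n\vol\{m\leq CR/r\},\qquad 1\leq R\leq\theta_0r.
$$
\end{prop}

\begin{proof}
Let $C_1h\leq\theta\leq\theta_1$, with $C_1$ large and $\theta_1$ small. We show that the number of resonances with $\re\sigma>0$ for which $h^2\sigma^2$ lies in
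$$
\mathcal B=\{|\re z-1|\leq c_0/2,\ |\im z|\leq\theta\}
$$
is at most $Ch^{-n}\vol\{m\leq4\theta/\tau\}$. This suffices. Indeed, take $\theta$ to be a large multiple of $R/r$, use boundedly many values of $h^{-1}\in[r,2r]$, and use the symmetry $\sigma\mapsto-\bar\sigma$.

{\em Step 1: a trace class correction.} Let $A=\{\psi>0,\ \tau m\leq4\theta\}$, and define $0\leq Q\leq\Id$ on $\cH$ by
$$
\langle Qu,v\rangle=\int_Au\bar v\,dV_h.
$$
On a ball of radius $h^{1/2}$ centered in $\supp\psi$, the weight $\Phi$ differs by $O(h)$ from the real part of a holomorphic affine function. The mean value inequality therefore gives $|u|^2e^{-2\Phi/h}\leq Ch^{-n}\|u\|^2$ on $\supp\psi$. For an orthonormal basis $u_j$ this says that $\sum|u_j|^2e^{-2\Phi/h}\leq Ch^{-n}$ there. So
\begin{equation}\label{eq:trace}
\tr Q\leq Ch^{-n}\vol\{m\leq4\theta/\tau\}.
\end{equation}

Consider the half-disc
$$
\mathcal D=\{|z-1+2i\theta|<3c_0/4,\ \im z>-2\theta\}.
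$$
For $z\in\mathcal D$ the bracket in \eqref{eq:positive} is at least $c\theta$ off $A$, and at least $-C\theta$ on $A$. Hence, with $\kappa$ a suitable multiple of $\theta$, the operator $B_1(z)=B(z)+\kappa Q$ satisfies
\begin{equation}\label{eq:accretive}
\re B_1(z)\geq c\theta+\tfrac12\kappa Q,\qquad z\in\mathcal D.
\end{equation}
In particular it is invertible. At $z_0=1+ic_0/2$, \eqref{eq:positive} gives the stronger bound $\re B_1(z_0)\geq c$.

{\em Step 2: the determinant.} On $\mathcal D$ define the holomorphic function
$$
D(z)=\det\big(B_1(z)^{-1}B(z)\big)=\det\big(\Id-\kappa Q^{1/2}B_1(z)^{-1}Q^{1/2}\big).
$$
The last operator is a contraction. Indeed, if $u=B_1^{-1}Q^{1/2}f$, then by \eqref{eq:accretive}
$$
\|f-\kappa Q^{1/2}u\|^2=\|f\|^2-2\kappa\re\langle B_1u,u\rangle+\kappa^2\langle Qu,u\rangle\leq\|f\|^2.
$$
Thus $|D|\leq1$ on $\mathcal D$. At $z_0$ the operator $\kappa Q^{1/2}B_1^{-1}Q^{1/2}$ has norm at most $C\theta\leq1/2$ and trace norm at most $C\theta\tr Q$. Hence $-\log|D(z_0)|\leq C\theta\tr Q$.

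The domain $\mathcal D$ is a translate of a fixed half-disc, and $z_0$ stays away from its boundary. By the Hopf lemma, the Green function of $\mathcal D$ with pole at $z_0$ is at least $c\theta$ on $\mathcal B$. By the Poisson--Jensen inequality, its sum over the zeros of $D$ is at most $-\log|D(z_0)|$. So $D$ has at most $C\tr Q$ zeros in $\mathcal B$.

{\em Step 3: resonances are zeros.} Let $\sigma_0$ be a resonance with $\re\sigma_0>0$ and $z_1=h^2\sigma_0^2\in\mathcal B$. For $e\in E(\sigma_0)$ put
$$
u(z)=(h^2S^2-z)^{-1}e\in E(\sigma_0)\subset\cH.
$$
This is meromorphic, with residue $-e$ at $z_1$, and $(h^2P-z)u(z)=e$. By \eqref{eq:reflect-res}, on $\Omega_-$
$$
u(z)-\omega(\sigma)\,u(z)\circ\iota=\Big((\omega(S)-\omega(\sigma))(h^2S^2-h^2\sigma^2)^{-1}e\Big)\circ\iota,
$$
which is holomorphic near $z_1$. So $B_1(z)^{-1}B(z)u(z)$ is holomorphic.

Consider the polar parts at $z_1$ of all meromorphic vectors which $B_1^{-1}B$ maps to holomorphic ones. By the Gohberg--Sigal factorization \cite[Appendix~C.4]{DZ}, they form a space whose dimension is the order of vanishing of $D$ at $z_1$. We have just embedded $E(\sigma_0)$ in this space. Step 2 and \eqref{eq:trace} now give the required bound.
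\end{proof}

\section{Results in sectors}\label{sec:results}
We can now state and prove the high energy results in full.

\begin{thm}\label{thm:main}
Let $g$ be an analytic even asymptotically hyperbolic metric in dimension $n$.
\begin{enumerate}
\item Suppose that $K=\emptyset$. For every $\chi\in C_c^\infty(X)$ there are $\theta_0,r_0,T,C>0$ such that the region
$$
|\re\sigma|\geq r_0,\qquad-\theta_0|\re\sigma|\leq\im\sigma\leq0
$$
contains no resonances, and in this region
$$
\|\chi\cR(\sigma)\chi\|_{L^2\to L^2}\leq C|\sigma|^{-1}e^{T|\im\sigma|}.
$$
\item Suppose that $K$ is hyperbolic and that its $s$-neighborhood in $SX$ has volume $O(s^{2(n-1-\delta)})$ as $s\to0$. Then
$$
N(r,R)\leq Cr^{1+\delta}R^{\,n-1-\delta},\qquad1\leq R\leq r.
$$
\item Suppose only that $K\neq\emptyset$. For every $\lambda>\lambda_{\max}$ there are $C,\theta_0>0$ such that
$$
N(r,R)\leq Cr^n\,\cV\big(\lambda^{-1}\log(r/R)\big),\qquad1\leq R\leq\theta_0r.
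$$
\end{enumerate}
\end{thm}

The volume hypothesis in (ii) holds whenever $2\delta+1$ exceeds the upper Minkowski dimension of $K$. For a convex cocompact quotient it holds with $\delta$ equal to the dimension of the limit set, since $K$ then has pure dimension $2\delta+1$; see \cite[Section~1]{DD}. Also $\cV(t)\to\vol K$ as $t\to\infty$, by invariance of the Liouville measure. So Theorems~\ref{thm:double} and \ref{thm:main} contain the theorem of the introduction.

\begin{proof}
For $R\leq\theta_0r$, part (ii) follows from Proposition~\ref{prop:count} and Lemma~\ref{lem:hyperbolic}, because $\vol\{m\leq\theta\}\leq C\theta^{n-1-\delta}$. For $\theta_0r\leq R\leq r$ it follows from the bound $O(r^n)$ of \cite{Je} for discs of radius $r$.

For (iii), apply Proposition~\ref{prop:count} and Lemma~\ref{lem:general} with some $\lambda'\in(\lambda_{\max},\lambda)$. The function $\cV$ is non-increasing, and $\lambda'^{-1}\log(r/CR)\geq\lambda^{-1}\log(r/R)$ when $R/r$ is small.

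We turn to (i). By symmetry we may assume $\re\sigma>0$. Choose $a$ so that $\supp\chi\subset X_{8a}$. The absence of resonances follows from Proposition~\ref{prop:count}, whose right hand side is now zero. Put $h=|\sigma|^{-1}$ and $z=h^2\sigma^2$. For small $\theta_0$ we have $|z-1|\leq c_0$. As $\psi=0$, Proposition~\ref{prop:positive} gives
\begin{equation}\label{eq:coercive}
\|u\|\leq C\|B(z)u\|,\qquad u\in\cH.
\end{equation}

Let $f\in C_c^\infty(X)$, $u_\pm=\cR(\pm\sigma)\chi f$ and $u=u_+-u_-$. Then $(P-\sigma^2)u=0$ on $X$, and both $u_\pm$ extend to $\cU'$. So $u\in\cH$ by Lemma~\ref{lem:extend} and Proposition~\ref{prop:weight}(i). The first term of \eqref{eq:B} vanishes for this $u$. For the second, \eqref{eq:reflect} gives
$$
u-\omega(\sigma)\,u\circ\iota=\big(\omega(\sigma)-\omega(-\sigma)\big)\,u_-\circ\iota\quad\text{on }\Omega_-.
$$
Since $\im(-\sigma)\geq0$, \eqref{eq:nontrap} bounds the $L^2$ norm of $u_-$ on compact sets by $C\|f\|_{L^2}$. Lemma~\ref{lem:extend}(ii) and Proposition~\ref{prop:weight}(ii) then give $|u_-|\leq Ce^{|\sigma|}\|f\|_{L^2}$ on $\iota\Omega_-$. By \eqref{eq:coercive}, $\|u\|\leq Ce^{C|\sigma|}\|f\|_{L^2}$.

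The set $\supp\chi$ is compact in $\Omega$, so the mean value inequality turns this into a bound of the same form for $\chi u$ in $L^2(X)$. As $u_+=u+u_-$, we obtain
$$
\|\chi\cR(\sigma)\chi\|_{L^2\to L^2}\leq Ce^{C|\sigma|}
$$
throughout the region.

Now consider $\sigma e^{-iT\sigma}\chi\cR(\sigma)\chi$, which is holomorphic and of exponential type in the region. It is bounded on the real edge by \eqref{eq:nontrap}, on the vertical edge by compactness, and on the lower edge if $T$ is large. By the Phragm\'en--Lindel\"of principle it is bounded in the whole region. This is the estimate in (i).
\end{proof}

\begin{rem}\label{rem:sharp}
Let $\Gamma$ be a torsion-free cocompact Fuchsian group acting on $\HH^3$, so that $n=3$ and $\delta=1$. Off the imaginary axis the resonances are $\pm r_j-i(l+\frac12)$, $l=0,1,\dots$, where $\frac14+r_j^2$ are the eigenvalues of $\Gamma\backslash\HH^2$ above $\frac14$; see \cite[Section~1]{DD}. Weyl's law gives $N(r,R)\asymp r^2R$ for large $r$ and $1\leq R\leq r$. So the bound in (ii) is attained throughout its range. We do not know whether it is attained by any $\Gamma\backslash\HH^n$ with non-integer $\delta$.
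\end{rem}

\begin{rem}
For convex cocompact $\Gamma\backslash\HH^n$, the non-real zeros of the Selberg zeta function are the numbers $s=\nu-i\sigma$ with $\sigma\notin i\RR$ a resonance, and the multiplicities agree \cite{PP}; see also \cite[Section~1]{DD}. By Theorem~\ref{thm:double}, the map $s\mapsto s(n-1-s)$ takes these zeros, with their multiplicities, onto the eigenvalues of $\hat P+\nu^2$ outside $(-\infty,\nu^2]$.
\end{rem}

\end{document}
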